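\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\U}{{\rm U}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\OO}{{\rm O}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Mp}{{\rm Mp}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\sw}{{\rm sw}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\an}{{\rm an}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\x}{\mathsf x}
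\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Restriction problems in positive characteristic]{Restrictions of representations of classical groups: positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The local conjecture of Gan, Gross and Prasad [GGP, Conjecture 17.3] uses root numbers to single out the member of a generic Vogan packet which carries a Bessel or Fourier--Jacobi model. It is formulated over every local field of characteristic different from $2$. The companion paper [GGP2], where it has the number 16.3, tests it for unitary groups, on the depth zero supercuspidal packets of DeBacker and Reeder and on groups in at most three variables.

\vskip 10pt

Over $p$-adic fields the conjecture has since become a theorem. The orthogonal case is due to Waldspurger and M{\oe}glin--Waldspurger [Wa2], [MW], the hermitian and skew-hermitian cases to Beuzart-Plessis and Gan--Ichino [BP1], [GI1], and the symplectic case to Atobe [At]. These proofs rest on harmonic analysis and endoscopy in characteristic zero. In positive characteristic, the closest results known to us are the uniqueness of the models for $p$ odd, due to Mezer [Me], and the local Langlands correspondence for split classical groups under restrictions on $p$, due to Ganapathy and Varma [GV].

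\vskip 10pt

Here we prove the conjecture, for all generic parameters, over a local field of characteristic $p>0$ in the following cases:

\begin{enumerate}[(i)]
\item $p$ odd: orthogonal, hermitian, symplectic--metaplectic and skew-hermitian pairs, in every codimension;
\vskip 5pt
\item $p=2$: hermitian pairs of codimension $1$ and skew-hermitian pairs of codimension $0$.
\end{enumerate}

\noindent By (i), the conjecture holds over every non-archimedean field for which it was stated. The Langlands--Vogan parameterization which it presupposes is constructed along the way. As in the $p$-adic theory, representations of $\SO(2n)$ are taken up to conjugation by $\OO(2n)$. Case (ii) lies outside the range of [GGP]. We do not treat orthogonal or symplectic groups in characteristic $2$.

\vskip 10pt

We deduce these results from the $p$-adic ones by the method of close fields of Deligne [De] and Kazhdan [Kaz]. Ganapathy has used this method to compare Hecke algebras, Whittaker models and Plancherel measures [Ga1], [Ga2], and Aizenbud, Avni and Gourevitch [AAG] have applied it to the pair $(\GL_{n+1},\GL_n)$. Working with a whole sequence of fields at once is in the spirit of [LH].

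Two things have to be added. The first is that Bessel and Fourier--Jacobi multiplicities of arbitrary irreducible representations, together with their $\Ext$ analogs, agree over sufficiently close fields (Theorem \ref{T:transfer}). The second is a bound for the level of a representation in terms of the conductor of its parameter, uniform in the field (Proposition \ref{P:level}). For large $p$ such bounds are known [GV], [Oi]. We obtain one for every $p$ from the doubling method and the Euler--Poincar\'e functions of Kottwitz.

\section{The restriction problem}\label{S:problem}

In this section, we fix notation, recall the $p$-adic results which we use, and state the main theorems.

Let $k_0$ be a non-archimedean local field of residue characteristic $p$, with ring of integers $\cO$, uniformizer $\varpi$ and a nontrivial additive character $\psi$. Let $k$ be either a separable quadratic extension of $k_0$, or $k_0$ itself; in the second case we assume that $p$ is odd. Write $x\mapsto\bar x$ for the involution of $k$ and $q$ for the order of its residue field, and fix $\theta\in k$ with $\theta+\bar\theta=1$. If $k\ne k_0$, we also fix $\delta\in k^\times$ with $\bar\delta=-\delta$, and a character $\mu$ of $k^\times$ extending $\omega_{k/k_0}$.

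Let $V$ be a nondegenerate $\epsilon$-hermitian space over $k$, the form being linear in the first variable, and let $G(V)$ be the identity component of its isometry group. By a classical group $G$ we mean $G(V)$ or, for $V$ symplectic, the double cover $\Mp(V)$. Irreducible representations of $\Mp(V)$ are always genuine.

For a space $W$ with $\epsilon=-1$, the Heisenberg group is
\[ H(W)=\{(w,z)\in W\times k: z-\bar z=\la w,w\ra\}, \]
with product $(w,z)(w',z')=(w+w',z+z'+\la w,w'\ra)$. If $k=k_0$, the form is first multiplied by $1/2$. The center is $k_0$. The irreducible representation with central character $\psi$ extends to the Weil representation $\omega$ of $H(W)\rtimes\Mp(W)$ or $H(W)\rtimes\U(W)$. In the unitary case the extension is fixed by two rules [HKS]. If $X\subset W$ is Lagrangian, the stabilizer of $X$ multiplies the $X$-invariant linear form on $\omega$ by $\mu(\det_X)|\det_X|_k^{1/2}$. Also, $\omega$ takes orthogonal sums to tensor products. In characteristic $2$, its existence is part of Lemma \ref{L:weil}.

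There are two basic cases of the restriction problem:
\begin{itemize}
\item[(B)] $\epsilon=1$, $V=W\oplus kv_0$ and $\nu=\CC$;
\item[(FJ)] $\epsilon=-1$, $V=W$ and $\nu=\omega$.
\end{itemize}
For irreducible representations $\pi$ of $G(V)$ and $\pi'$ of $G(W)$, put
\[ d^j(\pi,\pi')=\dim\Ext^j_{G(W)}(\pi\otimes\pi'\otimes\bar\nu,\CC),\qquad d=d^0. \]
In the symplectic case, $\pi$ is a representation of $\Mp(V)$.

An $L$-parameter is a selfdual or conjugate-dual representation $M$ of $WD(k)$ [GGP, \S 8]. We write $A_M$ for its component group, which is the group $A_M^+$ of [GGP] when $M$ is orthogonal. A parameter is generic if its adjoint $L$-function is regular at $s=1$. The distinguished character of $A_M\times A_N$ is $\chi_N\times\chi_M$, where $\chi_N(a)$ is equal to
\[ \begin{array}{ll}
\epsilon(M^a\otimes N)\det M^a(-1)^{\dim N/2}\det N(-1)^{\dim M^a/2} &\text{(orthogonal),}\\[3pt]
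\epsilon(M^a\otimes N,\ \psi(-\Tr(\delta\,\cdot))) &\text{(hermitian),}\\[3pt]
\epsilon(M^a\otimes N\otimes\mu^{-1},\ \psi(\Tr(\delta\,\cdot))) &\text{(skew-hermitian),}
\end{array} \]
and $\chi_M$ is defined symmetrically. In the symplectic case one uses the first formula, with the orthogonal parameter $N$ replaced by $N\oplus\CC$.

The labelling of a packet depends on a base point, that is, on a quasi-split form and a generic character. For $k=k_0$ we take the base points of [GGP, \S 17]. For $k\neq k_0$ we take those of [GI1, \S\S 2--3], which make sense in every characteristic. Namely, if $V_n^+$ is the hermitian space of dimension $n$ and discriminant $1$, the base pairs are $V_{n-1}^+\subset V_n^+$ and $W=\delta V_n^+$. For $n$ even, the generic character is $u\mapsto\psi(\la uf,f\ra)$ on the long simple root subgroup. Here the form is the skew-hermitian one, and $(e,f)$ is the hyperbolic pair on which this subgroup acts, with $ue=e$.

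\begin{thm}[the $p$-adic case]\label{T:padic}
Let $k_0$ have characteristic $0$. There is a bijection $\pi\leftrightarrow(M,\chi)$, with $\chi\in{\rm Irr}(A_M)$, which parameterizes the irreducible representations of the pure inner forms of $G$ and has the following properties.
\begin{enumerate}[(a)]
\item $\pi$ is square-integrable if and only if $M$ is discrete.
\item Let $\pi$ be a quotient of $\tau_1\times\cdots\times\tau_l\rtimes\pi_0$, where $\pi_0\leftrightarrow(M_0,\chi_0)$ is tempered, and the $\tau_j$ are essentially discrete series of general linear groups, with parameters $D_j$ and nonincreasing exponents $\geq0$. Then $M=M_0+\sum_j(D_j+\bar D_j^\vee)$ and $\chi|_{A_{M_0}}=\chi_0$.
\item For a discrete series $\tau$ of $\GL_m(k)$ with parameter $D$, the Plancherel measure $\mu_{\rm Pl}(s,\tau\otimes\pi)$ is a positive multiple of
\[ \gamma(s,D\otimes M^\vee,\psi_k)\gamma(-s,D^\vee\otimes M,\bar\psi_k)
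\gamma(2s,{\rm R}D,\psi)\gamma(-2s,{\rm R}D^\vee,\bar\psi). \]
The constant depends only on Haar measures, $\psi_k=\psi\circ\Tr_{k/k_0}$, and ${\rm R}$ is ${\rm Sym}^2$, $\wedge^2$ or ${\rm As}^\pm$, according to $G$.
\item For $M$ tempered, $\pi$ is generic for the base point if and only if $\chi=1$.
\item For $G=G(V)$, the $\gamma$-factor $\gamma(s,\pi,\psi)$ of the doubling method {\rm [LR]} is equal to $\gamma(s,M,\psi_k)$.
\item One always has $d(\pi,\pi')\le1$. If $M$ and $N$ are generic, exactly one member of the Vogan packet $\Pi_M\times\Pi_N$ lives on a relevant pure inner form and has $d=1$. It is the one labelled by $\chi_N\times\chi_M$.
\end{enumerate}
\end{thm}

For (a)--(e), see [Ar], [Mok], [KMSW], [Is], [CZ1, Theorem 2.5.1] and [CZ2], and the accounts in [AG, Appendix B] and [GI2, \S 5]. The parameterization for $\Mp(2n)$ is defined by theta correspondence with $\OO(2n+1)$ [GS]. Part (f) consists of [AGRS], [Wa3], [Sun] and the papers cited in the introduction.

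Our main results are the next two theorems. The notion of limit in the first one is made precise in \S \ref{S:LV}.

\begin{thm}\label{T:LV}
Let $k_0$ have characteristic $p>0$, with $p$ odd if $k=k_0$. For every classical group there is a bijection $\pi\leftrightarrow(M,\chi)$ satisfying {\rm (a)--(d)}, which is the limit of the bijections of Theorem \ref{T:padic} along every sequence of $p$-adic fields approximating $k_0$.
\end{thm}

\begin{thm}\label{T:main}
For this parameterization, statement {\rm (f)} holds in both basic cases. If $p$ is odd, then {\rm [GGP, Conjecture 17.3]} holds for orthogonal, hermitian, symplectic and skew-hermitian pairs $W\subset V$ of every codimension.
\end{thm}

We use freely the general theory of smooth representations [Be1], [Wa1], which is valid in all characteristics and for double covers (see [FP]).

\section{Close local fields}\label{S:close}

From now on $k_0$ has characteristic $p$. In this section, we set up a language for comparing it with nearby fields.

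An {\em approximating sequence} consists of local fields $k_{0,i}$ with uniformizers $\varpi_i$, and of ring isomorphisms
\[ \cO_i/\varpi_i^{\ell_i}\cong\cO/\varpi^{\ell_i},\qquad \varpi_i\mapsto\varpi,\qquad \ell_i\to\infty. \]
One may take $p$-adic fields with the residue field of $k_0$ and growing ramification. One may also take the constant sequence $k_{0,i}=k_0$, and we shall need both kinds.

Fix a nonprincipal ultrafilter on the indices. ``Almost all $i$'' refers to this ultrafilter, so a sequence with values in a finite set is almost constant. Let $L_0$ be the ultraproduct of the $k_{0,i}$. Let $R_0\subset L_0$ be the ring of {\em bounded} sequences, whose valuations are bounded below. Its maximal ideal consists of the {\em infinitesimal} sequences, whose valuations tend to $+\infty$ along the ultrafilter. Since the sets $\varpi^{-m}\cO/\varpi^m\cO$ are finite, the residue field of $R_0$ is $k_0$. We write $[x]$ for the reduction of $x$. The valuation ring $R_0$ is henselian, being a localization of the ultraproduct of the $\cO_i$.

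If $k\neq k_0$, lift the minimal polynomial of a generator of the integers of $k$. This gives quadratic extensions $k_i$ which approximate $k$. In all cases let $L$, $R$ and $\m$ be the ultraproduct of the $k_i$, its bounded elements and its infinitesimal elements. Since $k/k_0$ is separable, $R$ is \'etale over $R_0$, however ramified $k/k_0$ may be. We write $\|\cdot\|$ for the multiplicative valuation of $L$ with ring $R$. Every element of $L^\times$ is a unit of $R$ times $(\varpi_i^{n_i})$ for some integers $n_i$.

We lift $\theta$ and $\delta$ to $R$, preserving their traces. We choose characters $\psi_i$ with $\psi_i(z_i)=\psi([z])$ for each $z\in R_0$ and almost all $i$. Deligne's isomorphism [De] identifies the Weil groups of $k_0$ and $k_{0,i}$ modulo their $\ell_i$-th ramification subgroups, and matches $k$ with $k_i$. Hence a parameter $M$ gives parameters $M_i$ with $A_{M_i}=A_M$, and $\mu$ gives $\mu_i$. This is compatible with class field theory, conductors, and $L$- and $\epsilon$-factors [De, 3.6--3.7].

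Write $V=X\oplus V_\an\oplus X^*$. Choose dual bases $e_1,\dots,e_r$ and $f_1,\dots,f_r$ of the isotropic spaces $X$ and $X^*$, and an orthogonal basis of the anisotropic space $V_\an$. Lifting the Gram matrix gives a unimodular $R$-module $V_R$, and so spaces $V_L$ and $V_i$. Discriminants and Hilbert symbols are preserved, so pure inner forms, relevant pairs and base points correspond. The group $G(V_R)$ is smooth over $R_0$. Let $B$ be the minimal parabolic subgroup defined by $e_1,\dots,e_r$, and $U$ its unipotent radical. Let $T$ be the diagonal split torus, and $B^-$, $U^-$ the opposite groups. The congruence subgroups $K(m)=\{g\equiv1\bmod\varpi^m\}$, $m\geq1$, have Iwahori factorizations for all standard parabolic subgroups.

For a smooth affine group $\Gamma$ over $R_0$, we write $\Gamma$, $\Gamma_i$, $\Gamma^*$ and $\Gamma^b$ for its points over $k_0$, $k_{0,i}$, $L_0$ and $R_0$. By Hensel's lemma there is an exact sequence
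\[ 1\longrightarrow\Gamma^0\longrightarrow\Gamma^b\longrightarrow\Gamma\longrightarrow1. \]
For $g\in\Gamma$, we let $(g_i)$ denote a lift. The preimage of a compact open subgroup $K\subset\Gamma$ is the ultraproduct of compact open subgroups $K_i\subset\Gamma_i$. This is clear for congruence subgroups, and $K$ is a finite union of cosets of one of them.

The same holds for metaplectic groups. Since $p$ is odd, the cover splits uniquely over every pro-$p$ subgroup. Thus $\Sp^0$ lifts to a normal subgroup of the preimage $\Mp^b$ of $\Sp^b$. The quotient is a double cover of $\Sp(V)$ whose Steinberg symbol is the Hilbert symbol, so it is $\Mp(V)$.

Let $\Pi_i$ and $\Pi$ be smooth representations of $\Gamma_i$ and $\Gamma$. We say that $\Pi_i$ {\em converges} to $\Pi$, and write $\Pi_i\to\Pi$, if for each $K$ and almost all $i$ there are linear bijections $j_{K,i}:\Pi^K\to\Pi_i^{K_i}$ with the following property. Whenever $K'\subset gKg^{-1}$, one has
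\[ j_{K',i}\circ\Pi(g)=\Pi_i(g_i)\circ j_{K,i}\quad\text{on all of $\Pi^K$, for almost all $i$.} \]
The spaces $\Pi^K$ may be infinite dimensional, and the set of good $i$ is not allowed to depend on the vector.

\section{Cartan decompositions}\label{S:cartan}

In this section, we describe four homogeneous spaces over $L_0$ modulo bounded elements. For related decompositions over a single local field, see [KMS] and [BP2].

A self-dual lattice $\Lambda\subset V_L$ is the $R$-span of a basis whose Gram matrix lies in $\GL_n(R)$. We put $\|v\|_\Lambda=\max_{x\in\Lambda}\|\la v,x\ra\|$, which is the least $\|t\|$ with $v\in t\Lambda$.

\begin{lemma}\label{L:lattice}
Let $\Lambda$ and $\Lambda'$ be self-dual lattices.

\noindent {\rm (i)} If $V$ is anisotropic, then $\Lambda=\{v:\la v,v\ra\in R\}$. Otherwise $\Lambda$ is spanned by isotropic vectors and, unless $V$ is an orthogonal hyperbolic plane, their reductions do not lie in a finite union of proper subspaces of $\Lambda/\m\Lambda$.

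\noindent {\rm (ii)} There are mutually orthogonal hyperbolic pairs $(e'_j,f'_j)$, $1\le j\le r$, and elements with $\|t_1\|\geq\dots\geq\|t_r\|\geq1$, such that
\[ \Lambda=\Lambda_\an\oplus\bigoplus(Re'_j+Rf'_j),\qquad
\Lambda'=\Lambda_\an\oplus\bigoplus(Rt_j^{-1}e'_j+Rt_jf'_j). \]
\end{lemma}

\begin{proof}
(i) Nonzero isotropic vectors of $\Lambda/\m\Lambda$ lift, by Hensel's lemma. So $\Lambda/\m\Lambda$ is isotropic if and only if $V_L$ is, and, taking $\Lambda=V_R$, if and only if $V$ is. The first assertion follows. Let $(e,f)$ be a hyperbolic pair in $\Lambda/\m\Lambda$. The isotropic vectors of the form $f+v+ze$, with $v\perp e,f$, form an affine space over the infinite field $k_0$. Outside the excluded case, no nonzero linear form vanishes on it, and hence no finite product of such forms does. In the excluded case $e$ and $f$ span.

(ii) We may assume that $V$ is isotropic. By (i), the maximum $\|t\|\geq1$ of $\|\cdot\|_{\Lambda'}$ on $\Lambda$ is attained at an isotropic vector $e$. Complete $t^{-1}e$ to a hyperbolic pair $(t^{-1}e,\bar tf)$ in $\Lambda'$. The inclusion $\Lambda\subset t\Lambda'$ dualizes to $\Lambda'\subset t\Lambda$, so $f\in\Lambda$. Hence the plane spanned by $e,f$ splits off from both lattices, and we conclude by induction.
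\end{proof}

By Witt's theorem, $G(V)^*$ is therefore transitive on self-dual lattices. For a sequence $\lambda=(\lambda_i)$ of cocharacters of a split torus, put $a_\lambda=(\lambda_i(\varpi_i))$. Then
\begin{equation}\label{E:cartan}
G^*=\bigcup_{\lambda\ {\rm dominant}}G^ba_\lambda G^b,\qquad G^*=\bigcup_\lambda G^ba_\lambda U^*.
\end{equation}
For the full isometry group, the first formula is the lemma. To pass to $\SO(V)$, insert the reflection in a basis vector of $V_\an$ or, if $V_\an=0$, the reflection exchanging $e_r$ and $f_r$. Both preserve the dominant cone. The second formula follows from the projectivity of $G/B$ and from (i). It also holds with $U^-$ in place of $U$.

\vskip 10pt

We now introduce the four spaces. Each consists of a group $\Gamma$ acting on a space $Y$ with base point $y_0$, a central subgroup $Z$ which is trivial or additive, and subgroups $\bB$, $\bU^-$, $\bT$. Except in case II, the action is $(g,g')y=gyg'^{-1}$. We let $S$ be the stabilizer of $y_0$ in $\bB$.

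\vskip 5pt
\noindent{\bf I. The group.} Here $\Gamma=G\times G$, $Y=G$, $y_0=1$ and $Z=1$. We take $\bB=B\times B^-$, $\bU^-=U^-\times U$ and $\bT=T\times1$. Then $S$ is the diagonal copy of $B\cap B^-$.

\vskip 5pt
\noindent{\bf II. The Whittaker space.} Here $G$ is quasi-split, $Z=\mathbb G_a$, and $\xi:U^-\to Z$ is a generic homomorphism. We take $\Gamma=G\times Z$, and $Y$ is its quotient by the graph of $\xi$, with the obvious base point. Further $\bB=B\times Z$, $\bU^-=U^-$, $\bT=T$ and $S=1$.

\vskip 5pt
\noindent{\bf III. The Bessel space.} Here $\Gamma=G(V)\times G(W)$, $Y=G(V)$, $y_0=1$ and $Z=1$. Put $V^0=V$ and $V^1=W$. Suppose that $V^j=V^{j+1}\oplus kv_j$ has been defined and is isotropic. Then there is $v_{j+1}\in V^{j+1}$ such that
\[ b_j=v_j+v_{j+1} \]
is isotropic, and we let $V^{j+2}$ be its orthogonal complement in $V^{j+1}$. Stop at the first $l$ for which $V^l$ is anisotropic. We use $b_0,b_2,\dots$ as the vectors $e_j$ of $V$, and $b_1,b_3,\dots$ as those of $W$. The partner of $b_j$ is $(v_j-\bar\theta b_j)/\la v_j,v_j\ra$. This configuration lifts to $R$. We take $\bB=B_V\times B_W$, and likewise for $\bU^-$ and $\bT$. We shall see that $S=G(V^{l+1})$.

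\vskip 5pt
\noindent{\bf IV. The Fourier--Jacobi space.} Here $Y=H(W)\rtimes G(W)$, $\Gamma=Y\times G(W)$, and $Z$ is the center of $H(W)$. The base point is $y_0=(f_1+\dots+f_r,0)\in H(W)$. We take $\bT=T\times T$ and
\[ \bB=(H(X+W_\an)\rtimes B)\times B^-,\qquad \bU^-=(X^*\rtimes U^-)\times U, \]
where $H(X+W_\an)$ is the preimage of $X+W_\an$. We shall see that $S$ is the diagonal copy of $G(W_\an)$.

\vskip 5pt
A cocharacter of $\bT$ is called dominant if its weights on ${\rm Lie}\,\bB$ are $\geq0$. Its weights on ${\rm Lie}\,\bU^-$ are then $\leq0$. In each case $\bB\times\bU^-\to\Gamma$ is an open immersion.

\begin{lemma}\label{L:open}
The orbit map $\bB\to Y$ is smooth, and $\bB(k_0)y_0$ is the set of $k_0$-points of a Zariski open subset. The group $S$ is as stated, it commutes with $\bT$, and $Z\times S\times\bT\to\bB$ is a closed immersion.
\end{lemma}

\begin{proof}
Cases I and II are the big Bruhat cell. In case IV, the orbit consists of the products $bhu$ with $b\in B$, $u\in U^-$, and $h\in H(W)$ having all its $f_j$-coordinates nonzero. The elements of $\bB$ whose second component has trivial image in $G(W_\an)$ act simply transitively on this set.

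In case III, we let the isometry group of $W$ act on pairs of maximal isotropic flags in $V$ and $W$. Impose the open condition that the first line in $V$ is not contained in $W$. This line is then spanned by a unique $v_0+v$, with $v\in W$ and $\la v,v\ra=-\la v_0,v_0\ra$. The orbit map onto the variety of such $v$ is smooth, and is surjective on points by Witt's theorem. The fiber over $v_1$ is the same problem for the pair $V^2\subset V^1$, because $b_0^\perp/b_0\cong V^2$. By induction there is an open orbit with smooth orbit map, whose rational points form one orbit, and whose stabilizer is the isometry group of $V^{l+1}$. In the orthogonal case, either this stabilizer contains a reflection, or $V^{l+1}=0$ and reflections exchange the two components of the variety of flags. Either way the result passes to $\SO(W)$.

The last assertion can be read off from the description of $S$.
\end{proof}

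Call $y\in Y(L_0)$ {\em admissible} if $\psi([z])=1$ for every $z\in Z^b$ with $zy\in\Gamma^0y$. This property is invariant under $Z^*\Gamma^b$, and it is automatic when $Z=1$.

\begin{prop}\label{P:cartan}
Every admissible point lies in $Z^*\Gamma^ba_\lambda y_0$ for some sequence $\lambda$ of dominant cocharacters of $\bT$.
\end{prop}

\begin{proof}
It is enough to obtain dominance with respect to $\|\cdot\|$, since a bounded correction can be absorbed into $\Gamma^b$. Case I is (\ref{E:cartan}).

\vskip 5pt
{\em Case II.} By (\ref{E:cartan}) we may take $y=a_\lambda y_0$. If $a_\lambda$ is not dominant, then for some simple root subgroup of $U^-$, the conjugate $a_\lambda ua_\lambda^{-1}$ is infinitesimal for all bounded $u$ in it. Choosing $u$ with $\psi([\xi(u)])\neq1$ contradicts admissibility.

\vskip 5pt
{\em Case III.} Put $\Lambda_0=y^{-1}V_R$ and $\Lambda_1=W_R$. We move this pair by isometries of $W_L$. Suppose that $j<l$, and that self-dual lattices $\Lambda_j\subset V^j_L$ and $\Lambda_{j+1}\subset V_L^{j+1}$ are given. Put $\Lambda_{j+1}^+=\Lambda_{j+1}\oplus Rv_j$. By Lemma \ref{L:lattice}(i), there is an isotropic $b\in\Lambda_j$ at which $\|\la\cdot,v_j\ra\|$ attains its maximum on $\Lambda_j$. If $j+2<l$, we may arrange that $\|\cdot\|_{\Lambda_{j+1}^+}$ also attains its maximum at $b$. After applying an isometry of $V_L^{j+1}$ to all the lattices, we have
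\[ b=t_jb_j,\qquad \|t_j\|=\|v_j\|_{\Lambda_j}\geq1. \]
The vectors $t_jb_j$ and $\bar t_j^{-1}v_j$ lie in $\Lambda_j$ and span a unimodular plane. Its orthogonal complement in $\Lambda_j$ is a self-dual lattice $\Lambda_{j+2}\subset V_L^{j+2}$, and we continue. The last two lattices lie in anisotropic spaces, so they are the standard ones.

If $j+2<l$, then $t_{j+2}b_{j+2}\in\Lambda_j$, and the second maximality condition gives
\begin{align*}
\|t_{j+2}t_{j+1}\|&=\|\la t_{j+2}b_{j+2},t_{j+1}b_{j+1}\ra\|\\
&\leq\|t_{j+2}b_{j+2}\|_{\Lambda_{j+1}^+}\leq\|t_jb_j\|_{\Lambda_{j+1}^+}=\|t_jt_{j+1}\|.
\end{align*}
So $\|t_{j+2}\|\le\|t_j\|$. We have thus found an isometry $h$ of $W_L$ with $h\Lambda_0=a^{-1}V_R$ and $h\Lambda_1=a'^{-1}W_R$, where $(a,a')$ is dominant. Hence $y=\kappa aa'^{-1}\kappa'^{-1}$, with $\kappa$ and $\kappa'$ bounded isometries. In the orthogonal case, if $\det h=-1$, insert the reflection in a basis vector of $V^{l+1}$, or in $v_l$ if $V^{l+1}=0$. It preserves both dominant cones.

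\vskip 5pt
{\em Case IV.} By (\ref{E:cartan}) we may take $y=(w,z)a$, where $a\in T^*$, $af_j=s_jf_j$ and $\|s_1\|\geq\dots\geq\|s_r\|\geq1$. If $u$ and $a^{-1}ua$ are bounded, the element $(u,a^{-1}ua)\in\Gamma^b$ replaces $w$ by $uw$. Suppose that $u$, $a^{-1}ua$ and $v=uw-w$ are all infinitesimal. Then
\[ (uw,z)=(0,z')(v,\theta\la v,v\ra)(w,z),\qquad z'=-\la v,w\ra-\theta\la v,v\ra. \]
Fix $z_0\in R_0$ with $\psi([z_0])\neq1$. Admissibility forbids $\la v,w\ra\equiv-z_0\bmod\m$.

Let $b$ be $e_j$ or $f_j$, suppose that $x=\la w,b\ra$ is unbounded, and take for $u$ the transvection
\[ w'\mapsto w'+z_0(x\bar x)^{-1}\la w',b\ra b. \]
Then $u$ and $v$ are infinitesimal and $\la v,w\ra=-z_0$. The conjugate $a^{-1}ua$ is infinitesimal if $b=f_j$, or if $b=e_j$ and $\|x\|>\|s_j\|$. So these cases do not occur.

Next let $b$ be a basis vector of $W_\an$, and suppose that the $b$-coordinate $x$ of $w$ is unbounded. Put $c=-z_0/(x\bar x\la b,b\ra)$. Let $u$ fix $b^\perp$ and multiply $b$ by the norm one element $(1+\theta c)/(1-\bar\theta c)$. It commutes with $a$ and gives the same contradiction.

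Translating by $Z^*H(W)^b$, we may therefore assume that $z=0$ and $w=\sum x_jf_j$, with $1\le\|x_j\|\le\|s_j\|$. Elementary matrices $u\in\GL(X^*)$ allow us to add $cx_m$ to $x_j$ whenever $\|c\|\leq\min(1,\|s_j/s_m\|)$. In this way we raise each $\|x_j\|$ to
\[ \max_m\ \|x_m\|\min(1,\|s_j/s_m\|), \]
and these maxima do not change in the process. The formula shows that both $\|x_j\|$ and $\|s_j/x_j\|$ are now nonincreasing in $j$ and at least $1$. Let $t$ be the diagonal isometry with $tf_j=x_jf_j$ which is trivial on $W_\an$. Then $y=t\,y_0\,(t^{-1}a)$ has the required form.
\end{proof}

\noindent{\bf Remark:} Cases I and II include $G=\Mp(V)$. We then replace $B$, $B^-$ and $T$ by their preimages, and the unipotent groups by their canonical lifts. The preimage of $T$ is abelian. So we may lift $\lambda\mapsto a_\lambda$ to a homomorphism, by lifting the images of a basis first to $\Mp(V)$ and then to $\Mp^b$. With these conventions, the next section applies without change.

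\section{Hecke modules over close fields}\label{S:hecke}

In this section, we compare functions on $Y$ and on $Y_i$. The following proposition is a uniform version of the wavefront lemma (compare [SV, \S 5]).

\begin{prop}\label{P:orbit}
Let $g,g'\in\Gamma^b$ and $z\in Z^*$, and let $\lambda,\lambda'$ be dominant sequences. The relation
\begin{equation}\label{E:rel}
ga_\lambda y_0\in z\,\Gamma^0g'a_{\lambda'}y_0
\end{equation}
forces $z$ to be bounded. For bounded $z$, its validity depends only on $\lambda$, $\lambda'$, $[g]$, $[g']$ and $[z]$, and not on the approximating sequence.
\end{prop}

\begin{proof}
Conjugation by $a_\lambda$ on $\bB$, and by $a_\lambda^{-1}$ on $\bU^-$, multiplies each coordinate by some $(\varpi_i^{n_i})$ with $n_i\geq0$. The reduction of this factor is $\varpi^n$ if $n_i=n$ for almost all $i$, and $0$ otherwise. So these maps preserve bounded elements, and their reductions $c_\lambda$ and $c_\lambda^-$ depend only on $\lambda$.

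Let $\Omega_\lambda\subset\Gamma$ be the set of products $bu$, with $b\in\bB$ and $u\in\bU^-$, such that $c_\lambda^-(u)y_0\in\bB y_0$. By Lemma \ref{L:open} it is defined by a nonempty Zariski open condition, so it is open and dense. For each point of $\bB y_0$, fix once and for all an element of $\bB$ which carries $y_0$ to it.

Let $h\in\Gamma^b$ with $[h]\in\Omega_\lambda$, and write $h=bu$ with $b$ and $u$ bounded. By Hensel's lemma, $a_\lambda^{-1}ua_\lambda y_0=b_1y_0$, where $b_1\in\bB^b$ lifts the element we have fixed. Therefore
\[ ha_\lambda y_0=\beta a_\lambda y_0,\qquad \beta=b\cdot a_\lambda b_1a_\lambda^{-1}\in\bB^b, \]
and $[\beta]=[b]\,c_\lambda([b_1])$ depends only on $\lambda$ and $[h]$.

By density, there is an element of $\Gamma$ whose products with $[g]$ and $[g']$ lie in $\Omega_\lambda$ and $\Omega_{\lambda'}$. Translating (\ref{E:rel}) by a lift of it, we may assume that $[g]\in\Omega_\lambda$ and $[g']\in\Omega_{\lambda'}$. Let $\beta$ and $\beta'$ be attached to $g$ and $g'$ as above.

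Suppose that (\ref{E:rel}) holds, and absorb the element of $\Gamma^0$ into $g'$. Then $\beta a_\lambda y_0=z\beta'a_{\lambda'}y_0$, so that $\beta'^{-1}\beta=zsa_{\lambda'-\lambda}$ with $s\in S^*$. The left side is bounded. By Lemma \ref{L:open}, so are the three factors on the right. Thus
\begin{equation}\label{E:crit}
\text{$\lambda'-\lambda$ is almost constant, and }\ [\beta']^{-1}[\beta]\in[z]\,S\,[a_{\lambda'-\lambda}].
\end{equation}
Conversely, assume (\ref{E:crit}) and lift the element of $S$. We get $\beta\in\Gamma^0z\beta'S^ba_{\lambda'-\lambda}$, which gives (\ref{E:rel}). Condition (\ref{E:crit}) does not involve the approximating sequence.
\end{proof}

Let $\cS(Y)$ be the space of locally constant functions on $Y(k_0)$, compactly supported modulo $Z$, on which $Z$ acts by $\psi$.

\begin{thm}\label{T:conv}
In each of the four cases, $\cS(Y_i)\to\cS(Y)$.
\end{thm}

\begin{proof}
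Fix $K\subset\Gamma$. For a point $y$, let $\varphi_y\in\cS(Y)^K$ be the function supported on $ZKy$ with $\varphi_y(y)=1$ if there is one, and $0$ otherwise. These functions span $\cS(Y)^K$. The linear relations among them are determined by the sets
\[ E(y,y')=\{\psi(z):z\in Z,\ y\in zKy'\}. \]
Indeed, $\varphi_y\ne0$ exactly when $E(y,y)=\{1\}$. Two nonzero functions have disjoint supports if $E(y,y')$ is empty, and otherwise differ by its unique element.

We claim that for fixed $g,g'\in\Gamma$ and almost all $i$,
\begin{equation}\label{E:sets}
E\big(g\lambda(\varpi)y_0,\ g'\lambda'(\varpi)y_0\big)=E\big(g_i\lambda(\varpi_i)y_0,\ g_i'\lambda'(\varpi_i)y_0\big)
\end{equation}
for all dominant cocharacters $\lambda,\lambda'$ simultaneously. If not, then for almost all $i$ we can choose $\lambda_i$, $\lambda'_i$ and a value which lies in one side only, the side being the same for these $i$. The elements of $Z$ and $K$ which produce this value give a relation (\ref{E:rel}), either for our sequence or for the constant sequence. By Proposition \ref{P:orbit}, $z$ is bounded and the relation also holds for the other sequence, with the same reductions. So the value $\psi([z])$ lies in both sides for almost all $i$, a contradiction.

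Next, there is a finite set $C\subset\Gamma$ such that, for almost all $i$, the functions attached to the points $g_i\lambda(\varpi_i)y_0$, with $g\in C$ and $\lambda$ dominant, span $\cS(Y_i)^{K_i}$. To see this, exhaust the countable set $K\backslash\Gamma$ by finite sets $C_1\subset C_2\subset\cdots$. Suppose that each $C_n$ fails for almost all $i$. Let $n(i)$ be the largest $n\le i$ for which $C_n$ fails at $i$, and let $y_i$ be a point with $\varphi_{y_i}\neq0$ which witnesses this. Then $(y_i)$ is admissible and $n(i)\to\infty$ along the ultrafilter, contrary to Proposition \ref{P:cartan}. Enlarge $C$ so that it also serves for the constant sequence.

By (\ref{E:sets}), the rule
\[ j_{K,i}:\varphi_{g\lambda(\varpi)y_0}\longmapsto\varphi_{g_i\lambda(\varpi_i)y_0}\qquad(g\in C) \]
defines a linear bijection for almost all $i$. By (\ref{E:sets}) again, it is given by the same formula for any other fixed $g$, for almost all $i$ and all $\lambda$. This gives compatibility with translations. Finally, let $K'\subset K$. The function $\varphi_y$ for $K$ is the sum of the functions $\varphi_{uy}$ for $K'$, over those representatives $u\in K'\backslash K$ which give distinct $ZK'$-orbits. By (\ref{E:sets}) for $K'$, the same representatives serve on both sides.
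\end{proof}

Case I gives the isomorphism of Hecke algebras. For linear groups, such an isomorphism is due to Kazhdan and Ganapathy [Kaz], [Ga2]. We normalize Haar measures so that $K$ and $K_i$ have the same volume.

\begin{cor}\label{C:hecke}
For almost all $i$, the map $j_i:\cH(G,K)\to\cH(G_i,K_i)$ is an isomorphism of $*$-algebras which matches the bases of double cosets.
\end{cor}

\begin{proof}
It matches the bases by construction. For a fixed $h$, convergence gives $j_i(h*f)=j_i(h)*j_i(f)$ for all $f$, as well as $j_i(h^*)=j_i(h)^*$, for almost all $i$. Now use the fact that $\cH(G,K)$ is finitely generated [Be1].
\end{proof}

So an irreducible representation $\pi$ with $\pi^K\neq0$ has {\em transfers} $\pi_i$, which are the irreducible representations with $\pi_i^{K_i}\cong\pi^K$. The isomorphisms for different $K$ are compatible. Hence $\pi_i$ is independent of $K$ for almost all $i$, and $\pi_i\to\pi$. Transfer commutes with contragredients. It preserves square-integrability and compact support of matrix coefficients, since $j_i$ matches double cosets and is an isometry for the $L^2$-norms.

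For $\GL_m(k)$ the same statements hold by [Kaz]. Moreover, if $\tau$ has parameter $D$, then $\tau_i$ has parameter $D_i$ ([ABPS, Theorem 1.3], [Ga1]).

\begin{lemma}\label{L:ind}
Let $P$ be a standard parabolic subgroup of $G$, or the opposite of one, and let $\rho$ be an irreducible representation of its Levi factor. Then $\Ind_{P_i}^{G_i}\rho_i\to\Ind_P^G\rho$. Moreover, for matching Haar measures and almost all $i$,
\[ \mu_{\rm Pl}(s,\tau_i\otimes\pi_i)=\mu_{\rm Pl}(s,\tau\otimes\pi). \]
\end{lemma}

\begin{proof}
By (\ref{E:cartan}), representatives $x$ of the finite set $P\backslash G/K$ lift to representatives of $P_i\backslash G_i/K_i$. The image $K_x$ of $P\cap xKx^{-1}$ in the Levi factor corresponds to its analog over $k_{0,i}$. Evaluation at the points $x$ therefore identifies both spaces of fixed vectors with $\bigoplus_x\rho^{K_x}$. A fixed $g$ acts through finitely many identities $xg=bx'u$, with $b\in P$ and $u\in K$, and these lift. This proves convergence.

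Now let $\rho=\tau|\det|^s\otimes\pi$. A fixed Hecke operator acts on $\bigoplus_x\rho^{K_x}$ by a matrix of Laurent polynomials in $q^{-s}$, which is the same on both sides for almost all $i$. So, for almost all $i$, the Hecke modules agree for all $s$ at once, both for $P$ and for $P^-$. By generic irreducibility, the standard intertwining operators over $k_0$ and $k_{0,i}$ are proportional. Take $K=K(m)$ with $m$ large, and apply them to a function supported on $PK$. Both multiply its value at $1$ by the volume of the intersection of $K$ with the unipotent radical of $P^-$. So they are equal. The same applies in the opposite direction, and $\mu_{\rm Pl}^{-1}$ is the composite.
\end{proof}

\begin{lemma}\label{L:ext}
Let $G$ be a product of classical groups, let $\Pi_i\to\Pi$, and let $\pi$ be irreducible. For almost all $i$, we have $\Ext_G^j(\Pi,\pi)\cong\Ext^j_{G_i}(\Pi_i,\pi_i)$ for all $j$.
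\end{lemma}

\begin{proof}
Embed $\pi_i$ in a representation induced from a supercuspidal $\rho$. Since $\pi_i^{K_i}\ne0$, the previous proof shows that $\rho$ has a vector fixed by one of the groups $K_{x,i}$. So there is an $m$, independent of $i$, such that all Weyl conjugates of all unramified twists of $\rho$ have nonzero vectors fixed by the Levi part of $K(m)_i$. By Jacquet's lemma, every irreducible representation in the Bernstein component of $\pi_i$ has a $K(m)_i$-fixed vector. The same holds for $\pi$ when $m$ is large. Hence both $\Ext$ groups can be computed over the Hecke algebras of level $m$. For almost all $i$, these algebras are isomorphic, and so are the modules, by finite generation of the algebras.
\end{proof}

\section{Bessel and Fourier--Jacobi models}\label{S:models}

In this section, we show that the multiplicities are preserved by transfer. From now on the fields $k_{0,i}$ are $p$-adic.

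\begin{lemma}\label{L:weil}
Let $G$ be $\Mp(W)$ or $\U(W)$. The representation $\omega$ of $H(W)\rtimes G$ exists, and $\omega_i\to\omega$.
\end{lemma}

\begin{proof}
Suppose first that $W=X\oplus X^*$, and use the Schr\"odinger models $\cS(X_i^*)$. The vectors fixed by a given compact open subgroup of $H(W)$ are functions on $\varpi^{-m}\cO_k^r/\varpi^m\cO_k^r$, for some $m$ independent of $i$. These finite dimensional spaces are the same for $k$ and for $k_i$. Let $P$ and $P^-$ be the stabilizers of $X$ and $X^*$. On such a space, a fixed element of $H(W)$, $P$ or $P^-$ acts by a formula involving finitely many values of $\psi_i$ and $\mu_i$, absolute values, Weil indices and finite Fourier transforms. So it acts in the same way for almost all $i$.

The same formulas show that the space is fixed by the intersections of $K(m')_i$ with $P_i$ and $P_i^-$, for some $m'$ independent of $i$. It is then fixed by $K(m')_i$. Since $P$ and $P^-$ generate $G$, the $\omega_i$ converge to a smooth representation of $H(W)\rtimes G$ on $\cS(X^*)$. It has the properties which define $\omega$.

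For general $W$, let $W^-$ be $W$ with the opposite form. Choose a compact open subgroup of $H(W^-)$, and a character of it, whose eigenspace in the irreducible representation of $H(W^-)$ is a line. The corresponding eigenspace in the Weil representation of the split space $W\oplus W^-$ is that of $W$. This gives both existence and convergence.
\end{proof}

\begin{thm}\label{T:transfer}
In both basic cases, let $\pi$ and $\pi'$ be arbitrary irreducible representations. Then for almost all $i$,
\[ d^j(\pi,\pi')=d^j(\pi_i,\pi_i')\quad\text{for all $j\geq0$.} \]
Likewise, $\pi$ is generic for a given generic character if and only if almost all $\pi_i$ are generic for the corresponding one.
\end{thm}

\begin{proof}
In case (B), Frobenius reciprocity shows that $d^j(\pi,\pi')$ is the dimension of $\Ext^j_\Gamma(\cS(Y),\pi^\vee\boxtimes\pi'^\vee)$, with $Y$ as in case III. So Theorem \ref{T:conv} and Lemma \ref{L:ext} apply. The last assertion follows in the same way from case II.

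In case (FJ), let $G$ be $\Mp(W)$ or $\U(W)$, and let $Y$ be as in case IV. By the theorem of Stone and von Neumann, $\cS(Y)=\omega\otimes\Sigma$, where
\[ \Sigma=(\cS(Y)\otimes\bar\omega)_{H(W)}={\rm ind}_{\Delta G}^{G\times G(W)}\bar\omega. \]
Hence $d^j(\pi,\pi')=\dim\Ext^j(\Sigma,\pi^\vee\boxtimes\pi'^\vee)$, and it suffices to prove that $\Sigma_i\to\Sigma$.

Choose a compact open subgroup $A\subset H(W)$ and a character $\eta$ of $A$ whose eigenspace in $\omega$ is a line $\CC v$. Let $e_\eta$ be the associated projector. By Lemma \ref{L:weil} the eigenspace in $\omega_i$ is also a line. We identify $\Sigma$ with $v\otimes\Sigma=e_\eta\cS(Y)$, and similarly for $\Sigma_i$. If $K\subset G\times G(W)$ is small enough to fix $v$ and to normalize $(A,\eta)$, then
\[ \Sigma^K=e_\eta\,\cS(Y)^{K\ker\eta}. \]
Here $e_\eta$ acts as a finite sum of group elements. So the maps of Theorem \ref{T:conv} restrict to bijections $\Sigma^K\to\Sigma_i^{K_i}$.

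Given $g=(g_1,g_2)\in G\times G(W)$, choose $h\in H(W)$ with $e_\eta\,\omega(hg_1)v=cv$ and $c\neq0$. Then $g$ acts on $\Sigma$ as the operator $c^{-1}e_\eta hg$ of $\cS(Y)$. By Lemma \ref{L:weil}, the same formula holds on $\Sigma_i$, with the same $c$, for almost all $i$. Therefore $\Sigma_i\to\Sigma$.
\end{proof}

\section{Conductors and levels}\label{S:level}

The aim of this section is to show that a sequence of irreducible representations of the groups $G_i$ has bounded level if their parameters have bounded Swan conductor, and that transfers have bounded conductor.

Put $\x=q^{-s}$, and let $\ord$ denote the order of vanishing at $\x=0$. The conductor exponent of $M$ and the degree of its $L$-factor add up to $\sw(M)+\dim M$. Therefore
\begin{equation}\label{E:ord}
\ord\,\gamma(s,M,\psi_k)=\sw(M)+c\dim M,
\end{equation}
where $c$ depends only on $\psi_k$.

\begin{prop}\label{P:swan}
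If $\pi_i$ are the transfers of an irreducible representation $\pi$, their parameters have the same Swan conductor for almost all $i$.
\end{prop}

\begin{proof}
Let $\pi^\natural$ be the trivial representation or, for $G=\Mp(V)$, the even part of $\omega$. Its transfers are the representations of the same name, and their parameters have Swan conductor $0$. For any parameter $M$, the functional equation gives
\[ \gamma(s,M^\vee,\psi_k)\gamma(-s,M,\bar\psi_k)=\gamma(s,M^\vee,\psi_k)/\gamma(s+1,M^\vee,\psi_k). \]
Take $M$ to be the parameter of $\pi_i$ and $\tau$ the trivial character of $\GL_1$. By (\ref{E:ord}) and Theorem \ref{T:padic}(c), the ratio $\mu_{\rm Pl}(s,1\otimes\pi_i)/\mu_{\rm Pl}(s,1\otimes\pi_i^\natural)$ tends to $q^{\sw(M)}$ as $\x\to0$. By Lemma \ref{L:ind}, this ratio is the same for almost all $i$.
\end{proof}

For the other direction, let $G=G(V)$ have compact center. For $a\in\Z$, let $\Phi_a$ be the characteristic function of the set of $g$ such that $\det(1+g)$ has valuation $a$ in $k$. For a supercuspidal $\pi$, with a diagonal matrix coefficient $c_\pi$ such that $c_\pi(1)=1$, put
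\[ \Delta_\pi(\x)=\sum_a\x^a\int_Gc_\pi(g)\Phi_a(g)\,dg. \]
Since $c_\pi$ has compact support, this is a Laurent series which converges for $0<|\x|\leq1$. It is the scalar by which the class function $|\det(1+g)|_k^s$ acts on $\pi$.

\begin{lemma}\label{L:doubling}
In any characteristic, $\Delta_\pi\neq0$. Over a $p$-adic field, the difference $\ord\,\Delta_\pi-\sw(M)$ is the same for all supercuspidal representations $\pi\leftrightarrow(M,\chi)$ of $G$.
\end{lemma}

\begin{proof}
Let $G'$ be the full isometry group of $V$, and let $\pi^+$ be an irreducible representation of $G'$ containing $\pi$. Let $I(s)$ be the degenerate principal series on the variety of Lagrangians in $V\oplus V^-$. The graphs of the elements of $G'$ form the open $G'\times G'$-orbit, so $C_c^\infty(G')\subset I(s)$.

For ${\rm Re}\,s$ large, the standard intertwining operator $I(s)\to I(-s)$ is the integral operator with kernel $|\det\la x,y\ra|_k^{s-\rho}$. Here $\la x,y\ra$ is the pairing between two Lagrangians with bases, and $\rho$ is a constant. On the graphs of $g$ and $g'$, this pairing is $\la(1-g'^{-1}g)v,v'\ra$. So on the open orbit the operator is convolution with $|\det(1-g)|_k^{s-\rho}$, up to a nonzero factor depending only on $V$ and $s$. This function vanishes outside $(-1)\cdot G$, and it acts on $\pi^+$ by the scalar $\pi^+(-1)\Delta_\pi(q^{\rho}\x)$.

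A Lagrangian $x$ outside the open orbit meets $V$ nontrivially. The unipotent radical of the stabilizer of $x\cap V$ in $G$ preserves $x$ and acts unipotently on it. Hence $I(s)/C_c^\infty(G')$ is filtered by representations parabolically induced from proper parabolic subgroups of $G\times1$, and has no supercuspidal subquotient. So $I(s)$ and $C_c^\infty(G')$ have the same supercuspidal part. As the intertwining operator is bijective for generic $s$, we get $\Delta_\pi\ne0$.

Up to sign, $\gamma(s+1/2,\pi,\psi)$ is defined in [LR] as the factor by which the intertwining operator multiplies the zeta integrals, times a normalizing factor which does not depend on $\pi$. We have just computed the first factor. The second assertion now follows from (\ref{E:ord}) and Theorem \ref{T:padic}(e).
\end{proof}

Let $\varpi_k$ be a uniformizer of $k$. An $\cO_k$-lattice $\cL\subset V$, with dual $\cL^\sharp$, is {\em almost self-dual} if $\varpi_k\cL^\sharp\subset\cL\subset\cL^\sharp$. We put
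\[ K(\cL,m)=\{g\in G:(g-1)\cL\subset\varpi_k^m\cL\}. \]

\begin{lemma}\label{L:EP}
Over a $p$-adic field, let $\pi$ be supercuspidal and let $a=\ord\,\Delta_\pi$. Then $a\geq0$, and $\pi$ has a nonzero vector fixed by $K(\cL,a+1)$ for some almost self-dual lattice $\cL$.
\end{lemma}

\begin{proof}
We adapt the construction of [Ko, \S 2]. Duality acts on the building of ${\rm PGL}(V)$ by an isometric involution. Its fixed set $\mathcal B$ is nonempty and convex. It is the subcomplex of the barycentric subdivision whose vertices are the periodic lattice chains stable under duality. Each such chain contains an almost self-dual lattice. There are finitely many $G$-orbits of these lattices, since their Gram matrices form a compact set in which equivalence classes are open. So $G$ has finitely many orbits on simplices. The stabilizer $G_\sigma$ of a simplex $\sigma$ is the compact open subgroup which preserves every lattice in the largest chain of $\sigma$. Put
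\[ f=\sum_{\sigma\in G\backslash\mathcal B}(-1)^{\dim\sigma}\vol(G_\sigma)^{-1}1_{G_\sigma}. \]

Let $t$ be strongly regular, and write its centralizer as $T_t=T_c\times\Z^n$ with $T_c$ compact. The orbital integral of $f$ at $t$ is the finite sum
\[ \sum_{\sigma\in T_t\backslash\mathcal B^t}(-1)^{\dim\sigma}\vol(T_t\cap G_\sigma)^{-1}
=\vol(T_c)^{-1}\,{\rm Euler}(\Z^n\backslash\mathcal B^t). \]
The set $\mathcal B^t$ is empty or contractible, and $\Z^n$ acts freely on it. It is nonempty when $n=0$, by the fixed point theorem. So the orbital integral is $\vol(T_t)^{-1}$ for elliptic $t$, and $0$ otherwise.

By Harish-Chandra's character formula and the Selberg principle, the orbital integrals of $\deg(\pi)c_\pi$ are those of $f$ multiplied by the character of $\pi$. Since $\Phi_a$ is a class function, Weyl's integration formula gives
\[ {\rm tr}\,\pi(f\Phi_a)=\deg(\pi)\int_Gc_\pi\Phi_a\neq0. \]
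Hence $\pi(1_{G_\sigma}\Phi_a)\neq0$ for some $\sigma$, and in particular $a\geq0$. Let $\cL$ be an almost self-dual lattice in the largest chain of $\sigma$. Then $K(\cL,a+1)\subset G_\sigma$, and
\[ \det(1+ug)\equiv\det(1+g)\bmod\varpi_k^{a+1} \]
for $u\in K(\cL,a+1)$ and $g\in G_\sigma$. So the image of $\pi(1_{G_\sigma}\Phi_a)$ is fixed by $K(\cL,a+1)$.
\end{proof}

\begin{prop}\label{P:level}
Let $G$ be a classical group, and let $\pi_i$ be any irreducible representations of the groups $G_i$ whose parameters have bounded Swan conductor. Then there is a compact open subgroup $K\subset G$ such that $\pi_i^{K_i}\neq0$ for almost all $i$.
\end{prop}

\begin{proof}
We say that a sequence has bounded level if it satisfies the conclusion. Bases of almost self-dual lattices $\cL_i\subset V_i$ span a self-dual $R$-lattice, and by Lemma \ref{L:lattice} this is a translate of $V_R$. So, after conjugation, they are related to the standard bases by an element of $\GL_n(R)$. It follows that bounded level is equivalent to the existence of vectors fixed by $K(\cL_i,m)$, for some almost self-dual $\cL_i$ and some $m$ independent of $i$.

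Suppose first that $G=G(V)$ has compact center and that the $\pi_i$ are supercuspidal. Choose a supercuspidal representation $\pi^\circ$ of $G$ (one exists by [Kr]), and put $a^\circ=\ord\,\Delta_{\pi^\circ}$. This is finite by Lemma \ref{L:doubling}. The transfers $\pi_i^\circ$ are supercuspidal, and their coefficients are supported on the finitely many double cosets which match those of $\pi^\circ$. So the coefficient of $\x^{a^\circ}$ is the same finite sum for $\pi^\circ$ and for almost all $\pi_i^\circ$. Hence $\ord\,\Delta_{\pi_i^\circ}\leq a^\circ$. By Lemma \ref{L:doubling}, $\ord\,\Delta_{\pi_i}$ is at most $a^\circ$ plus the Swan conductor of the parameter of $\pi_i$. Lemma \ref{L:EP} now shows that the level is bounded.

For general representations of $G(V_i)$, embed $\pi_i$ in $\rho_1\times\dots\times\rho_l\rtimes\rho_0$, with all factors supercuspidal. The Levi subgroup is the same for almost all $i$. We count a split $\SO(2)$ as a factor $\GL_1$, so that the classical factor has compact center. By the multiplicativity of $\gamma$-factors [LR] and (\ref{E:ord}), the Swan conductors of the parameters satisfy
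\[ \sw(\pi_i)=\sw(\rho_0)+2\sum_{j\geq1}\sw(\rho_j). \]
So every term is bounded. The level of $\rho_0$ is bounded by the previous case, and those of the other $\rho_j$ by the theory of new vectors [JPSS]. Jacquet's lemma then bounds the level of $\pi_i$.

Finally, a representation of $\Mp(2n)$ is the theta lift of a representation of some $\OO(2n+1)$ with the same parameter. Since $p$ is odd, theta correspondence preserves depth [Pan], and the Moy--Prasad groups are the congruence subgroups of self-dual lattice functions. So bounded depth is equivalent to bounded level, by the first paragraph, and this case follows from the orthogonal one.
\end{proof}

\section{Langlands--Vogan packets in characteristic $p$}\label{S:LV}

In this section, we construct the parameterization from a fixed approximating sequence of $p$-adic fields. We write $\pi\leftrightarrow(M,\chi)$ if
\[ \pi_i\leftrightarrow(M_i,\chi)\quad\text{for almost all $i$.} \]
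This is the limit meant in Theorem \ref{T:LV}. For $\SO(2n)$, note that transfer commutes with conjugation by a fixed reflection.

\begin{prop}\label{P:LV}
This relation is a bijection, and it has the properties {\rm (a)--(d)} of Theorem \ref{T:padic}.
\end{prop}

\begin{proof}
{\em Every $\pi$ has a parameter.} Let $\pi$ be square-integrable. Then so are the $\pi_i$, and their parameters are discrete. By Proposition \ref{P:swan}, these parameters are trivial on a fixed ramification subgroup, so they come from discrete parameters over $k$ of bounded conductor. There are only finitely many of those. Indeed, there are finitely many inertial classes of irreducible representations of the Weil group with bounded dimension and conductor, and each has at most two selfdual or conjugate-dual members. So the pair $(M,\chi)$ is almost constant.

A general $\pi$ is a quotient of some $I=\tau_1\times\dots\times\tau_l\rtimes\pi_0$ as in (b), with $\pi_0$ square-integrable. By Lemmas \ref{L:ind} and \ref{L:ext}, $\pi_i$ is a quotient of the corresponding representation $I_i$. So its parameter is $M_i$, with $M$ given by the formula in (b). Its character is almost constant, since $A_M$ is finite. The same argument, with $\pi_0$ tempered, proves (b).

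\vskip 5pt
{\em Injectivity.} If $\pi$ and $\pi'$ have the same pair $(M,\chi)$, then almost all their transfers agree. So $\pi$ and $\pi'$ agree, by Corollary \ref{C:hecke}.

\vskip 5pt
{\em Surjectivity.} Given $(M,\chi)$, let $\sigma_i\leftrightarrow(M_i,\chi)$. Almost all $\sigma_i$ live on the same pure inner form $G$. By Proposition \ref{P:level}, they have $K_i$-fixed vectors for some $K$. Thus $\sigma_i$ corresponds, under Corollary \ref{C:hecke}, to a simple $\cH(G,K)$-module. It suffices to show that these modules lie in a finite set, for then one of them occurs for almost all $i$.

If $M$ is discrete, they belong to square-integrable representations with a $K$-fixed vector, and these are finite in number [Wa1]. In general $\sigma_i$ is a quotient of some $I_i$ as above, where the inducing data are transfers of fixed representations, by the discrete case. Then $\sigma_i^{K_i}$ is one of the finitely many simple quotients of $I_i^{K_i}\cong I^K$.

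\vskip 5pt
Property (a) follows from Corollary \ref{C:hecke}. Property (c) follows from Lemma \ref{L:ind} and Deligne's comparison of local factors, and (d) from Theorem \ref{T:transfer}.
\end{proof}

\section{The distinguished character}

We can now finish the proofs of the main theorems. We first prove Theorem \ref{T:main} for the bijection of Proposition \ref{P:LV}, and then use it to show that this bijection is canonical.

\begin{proof}[Proof of Theorem \ref{T:main}]
Consider a basic case, and let $\pi\leftrightarrow(M,\chi)$ and $\pi'\leftrightarrow(N,\chi')$. They live on a relevant pair if and only if their transfers do. In that case Theorem \ref{T:transfer} gives
\[ d(\pi,\pi')=d(\pi_i,\pi_i')\leq1 \]
for almost all $i$.

Suppose that $M$ and $N$ are generic. Deligne's isomorphism preserves $L$-factors, so $M_i$ and $N_i$ are generic. It preserves $\epsilon$-factors and the values of determinants at $-1$, so
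\[ \chi_{N_i}\times\chi_{M_i}=\chi_N\times\chi_M. \]
By Theorem \ref{T:padic}(f), the pair $(\pi,\pi')$ is relevant with $d(\pi,\pi')=1$ exactly when $\chi\times\chi'$ is this character. By Proposition \ref{P:LV}, there is exactly one pair with this label.

For $p$ odd, [GGP, Theorem 19.1] reduces the conjecture in any codimension to the basic cases. That reduction uses the Mackey theory of [GGP, \S\S 15--16], which holds in odd characteristic (see also [Me, \S 1.1]), and the compatibility (b) of the parameterization with induction. So it applies here.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:LV}]
It remains to show that the bijection does not depend on the approximating sequence, the lifted data or the ultrafilter. By (b) and the Langlands classification, we need only consider a tempered representation $\pi$.

Let $D$ be irreducible and tempered. The product of the first two factors in (c) vanishes at $s=0$ to order twice the multiplicity of $D$ in $M$. So the Plancherel measures of $\pi$ determine $M$.

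To determine $\chi$, we regard $\pi$ as a member of a basic pair, on the larger space in case (B). In case (B) this may require a change of base point. That is harmless, because such a change multiplies $\chi$ by an explicit character which depends only on $M$ and the two base points ([GGP, \S 9], [Kal]), and is compatible with Deligne's isomorphism.

We claim that there is a tempered $\pi'$ which pairs with $\pi$ to give $d\neq0$ (compare [GS, \S 12]). The matrix coefficients of $\pi\otimes\bar\nu$ are square-integrable on $G(W)$, or on its double cover. Indeed, let $t$ be a dominant element of the split torus of $G(W)$, with entries $t_j$. By Harish-Chandra's bound for tempered coefficients and, in case (FJ), the Schr\"odinger model, the coefficients at $t$ are bounded by
\[ \delta_{B_W}(t)^{1/2}\prod_j\min(|t_j|_k,|t_j|_k^{-1})^{1/2} \]
times a polynomial in the valuations of the $t_j$. So $\pi\otimes\bar\nu$ has a nonzero equivariant map to the regular representation. Its dimension is countable, so this map can be evaluated at almost every point of the Plancherel decomposition [Be2]. This proves the claim.

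The parameter $N$ of $\pi'$ is independent of all choices, as we have just seen. By Theorem \ref{T:main}, every one of our bijections assigns to $\pi$ the character $\chi=\chi_N$.
\end{proof}

\noindent{\bf Remark:} Theorem \ref{T:transfer} makes no assumption on the parameters. So any $p$-adic formula for $d^j(\pi,\pi')$ in terms of $(M,\chi)$ and $(N,\chi')$ which is invariant under Deligne's isomorphism also holds in characteristic $p$. This applies, for example, to results on non-generic packets of the kind studied in [CCW].

\end{document}
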